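\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}\newcommand{\g}{\gamma}\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}\newcommand{\ii}{\mathrm i}
\newcommand{\bk}{\mathbf k}\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Asymptotic density of wave breaking]{Asymptotic density of wave breaking for perturbations of the Degasperis-Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
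We study quasi-linear Hamiltonian perturbations of the dispersive Degasperis-Procesi equation on the circle. In the integrable case all small smooth solutions are global. We prove that every perturbation whose density has a zero of finite order, at least five, destroys this property in every direction of the phase space. For any smooth profile $u_*$ and all small $\e$ there is an open set of data, at distance $o(\e)$ from $\e u_*$ in any given Sobolev norm, whose solutions keep size $\e$ and develop an infinite slope in finite time. The mechanism is mode locking of the characteristics. The main step is to show, by continuation to complex wave numbers, that a dense family of Arnold tongues is open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

In this paper we prove that singularities form from small smooth data for the equation
\begin{equation}\label{DP}
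u_t-u_{xxt}+u_{xxx}-4u_x-uu_{xxx}-3u_xu_{xx}+4uu_x-(4-\pa_{xx})\pa_x f'(u)=0,
\end{equation}
where $x\in\T:=\R/2\pi\Z$ and $f\in C^\infty(\R,\R)$. The case $f=0$ is the dispersive Degasperis-Procesi (DP) equation, which is completely integrable \cite{DHH}. For any $f$ one can write \eqref{DP} as $u_t=J\nabla H(u)$ with
\[
H(u)=\int_\T \frac{u^2}{2}-\frac{u^3}{6}+f(u)\,dx,\qquad J=(1-\pa_{xx})^{-1}(4-\pa_{xx})\pa_x .
\]
We work in the space $C_0^\infty$ of smooth real functions on $\T$ with zero mean, and $\|\cdot\|_s$ is the $H^s$ norm. The origin is an elliptic equilibrium with frequencies
\[
\lambda(k)=k+\mu(k),\qquad \mu(k):=\frac{3k}{1+k^2}.
\]

If $f=0$ the origin is Lyapunov stable in high Sobolev norms, by a theorem of Feola, Giuliani and Pasquali \cite{FGPa}. If $f=O(u^9)$, Feola, Giuliani and Procesi \cite{FGP} constructed Cantor families of small, linearly stable, quasi-periodic solutions. Their theorem leaves open what happens outside these families, and in particular whether small solutions are still global. We show that they are not. Our only hypothesis is that
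\begin{equation}\label{hyp}
f \text{ has a zero of finite order } n\ge5 \text{ at the origin.}
\end{equation}

\begin{defi}
A datum $u_0\in C_0^\infty$ \emph{breaks} at time $T_*<\infty$ if the corresponding solution is smooth and bounded on $[0,T_*)\times\T$ and $\min_x u_x(t,x)\to-\infty$ as $t\to T_*$.
\end{defi}

\begin{Teo}\label{main}
Assume \eqref{hyp}. For any $u_*\in C_0^\infty$, $s\in\N$ and $\varrho>0$ there exist $\e_0,\mathtt C>0$ such that the following holds. For every $0<\e\le\e_0$ there is a trigonometric polynomial $u_\e\in C_0^\infty$ with
\[
\|u_\e-\e u_*\|_s\le\varrho\,\e
\]
such that every $u_0\in C_0^\infty$ with $\|u_0-u_\e\|_2\le\e^{\mathtt C}$ breaks at a time $T_*\le\e^{-\mathtt C}$. The solution satisfies $|u|\le\mathtt C\e$ on $[0,T_*)\times\T$.
\end{Teo}

Thus the breaking data, rescaled by $\e^{-1}$, become dense in $C_0^\infty$ as $\e\to0$. No parameter and no genericity condition on $f$ is involved. For analytic densities we obtain a dynamical characterization of the integrable equation.

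\begin{Teo}[Rigidity]\label{rigid}
Let $f=O(u^5)$ be real analytic.
\begin{itemize}
\item[(i)] If $f\equiv0$, all data in $C_0^\infty$ with small $H^3$ norm generate global solutions.
\item[(ii)] If $f\not\equiv0$, then for any sequence $\e_i\downarrow0$ there is a residual set of $u_*\in C_0^\infty$ such that $\e_iu_*$ breaks for infinitely many $i$.
\end{itemize}
\end{Teo}

The proof has to overcome three difficulties.
\begin{itemize}
\item For small smooth data dispersion dominates steepening. The slope can only grow through a resonant effect, acting for a time much longer than the one given by the local theory.
\item To come close to an arbitrary profile we need resonances of arbitrarily high order. Their coefficients depend on many Taylor coefficients of $f$ and all vanish when $f=0$. We must exclude cancellations for \emph{every} $f$ as in \eqref{hyp}.
\item The solution has to be followed up to the singularity, long after its high Sobolev norms have become large.
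\end{itemize}

\subsubsection*{The KAM tori}
Hypothesis \eqref{hyp} covers every density considered in \cite{FGP} which is not flat at the origin. After division by their size $\e$, the quasi-periodic solutions of \cite{FGP} approach a compact set of trigonometric polynomials. Applying Theorem \ref{main} to a finite net of this set, we see that each point of each of those tori is at $H^s$ distance $o(\e)$ from an open set of breaking data.

\subsubsection*{Scope of the result}
The density in Theorem \ref{main} is asymptotic. We do not prove that breaking data are dense in a fixed neighbourhood of the origin, nor that they accumulate on an individual torus. The case $n=4$ and flat densities are not treated.

\subsection{Some literature}
KAM theory for autonomous quasi-linear PDEs was developed in \cite{BBM,BBHM,FGP}. These works discard the parameters for which the rotation number of the transport term resonates with the frequencies of the torus, whenever such resonances can occur. Our solutions start in resonant regions of this kind.

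Growth of Sobolev norms from small data was proved for the cubic NLS on $\T^2$ in \cite{CKSTT}, and for a quasi-linear NLS in \cite{CGIS}. Baire arguments were used in this context in \cite{Hani}. The results closest to ours are due to Maspero and Murgante \cite{MM}, for a fractional NLS, and to Langella, Maspero, Murgante and Terracina \cite{LMMT}, for water waves with vorticity. There two specially chosen modes create a stationary transport field which changes sign and drives energy to high frequencies. The idea of exploiting such a field comes from these papers and from the linear theory \cite{LP,CS,RR}. They prove large finite growth of high norms, and \cite{LMMT} leaves open whether the cascade ends in a singularity.

The classical breaking criteria, see for instance \cite{CE,LY,Hur,SW}, require a steep slope or a change of sign of the momentum. Such conditions exclude data which are small in $C^\infty$. We know of no earlier result showing that small smooth data break for an equation possessing KAM tori.

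\subsection{The general strategy and scheme of the proof}
In \textbf{section} \ref{sec:set} we collect the basic identities. In \textbf{section} \ref{sec:tori} we construct formal invariant tori by Lindstedt series. Besides the Fourier modes of $u_*$ they contain some auxiliary modes, whose wave numbers are treated as indeterminates.

In \textbf{section} \ref{sec:char} we choose a resonance $\ell_*$ of the characteristic flow which involves only the modes $1,2,3$ and passes close to $u_*$. The resonant drift is expressed as a sum over lattice paths.

In \textbf{section} \ref{sec:open} we prove that this drift does not vanish. As a function of the auxiliary wave numbers it has complex poles, where it factors into interactions involving only the first Taylor coefficient of $f$. An iterated residue isolates a sum of terms of one sign. Resonant coefficients as obstructions to integrability go back to Poincar\'e and, for PDEs, to \cite{ZS}. The factorization is analogous to that of tree amplitudes in field theory.

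In \textbf{section} \ref{sec:app} we give integer values to the auxiliary wave numbers. This produces an approximate solution with an attracting characteristic.

In \textbf{section} \ref{sec:break} we add a tiny ripple, whose slope is amplified along that characteristic until it blows up. The error is measured by the wave action, an $H^{-1/2}$ norm which does not feel the compression. It can be propagated using only an \emph{upper} bound on the slope, hence up to the singularity.

\section{Functional setting}\label{sec:set}

We write $\N=\{1,2,\dots\}$ and $u=\sum u_ke^{\ii kx}$. Set $\Lambda:=(1-\pa_{xx})^{-1}$ and
\[
\phi(u):=u-\tfrac12u^2+f'(u),\qquad c(u):=-\phi'(u),\qquad \cD:=\pa_t+c(u)\pa_x,\qquad d:=n-2\ge3 .
\]
Since $J=\pa_x(1+3\Lambda)$, the equation $u_t=J\phi(u)$ reads $\cD u=P_x$ with $P:=3\Lambda\phi(u)$. By the standard local theory \cite{Kato}, a smooth datum generates a unique smooth solution, which continues as long as its $C^1$ norm is bounded. Let $F:=1-u+u_{xx}$. Differentiating and using $P_{xx}=P-3\phi(u)$ we find
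\begin{gather}
\cD u_x=-c'(u)u_x^2+P-3\phi(u),\label{riccati}\\
\cD F+3c(u)_xF=-3\big(f''(u)+(1-u)f'''(u)\big)u_x+f''''(u)u_x^3 .\label{momentum}
\end{gather}

\noindent{\bf Interaction coefficients.} One has
\begin{equation}\label{three}
\lambda(k)+\lambda(l)-\lambda(k+l)=\frac{3kl(k+l)(3+k^2+kl+l^2)}{(1+k^2)(1+l^2)(1+(k+l)^2)} .
\end{equation}
We set $B(k,-k):=0$ and, for $k+l\ne0$,
\begin{equation}\label{B}
B(k,l):=\frac{\lambda(k+l)}{\lambda(k)+\lambda(l)-\lambda(k+l)}=\frac{(4+(k+l)^2)(1+k^2)(1+l^2)}{3kl(3+k^2+kl+l^2)} .
\end{equation}
The twist coefficients, which appear also in \cite{FGP}, are $A(k,\pm k):=\frac12B(k,k)$ and, for $l\neq\pm k$,
\begin{equation}\label{A}
A(k,l):=B(k,l)+B(k,-l)=\frac23\,\frac{(1+k^2)(1+l^2)(2+k^2+l^2)}{(3+k^2+l^2)^2-k^2l^2}.
\end{equation}
Finally we put $\kappa(k,l):=\lambda(k)A(k,l)-\frac23k(1+l^2)$.

The next two lemmata are proved in the Appendices. The first is the quartic case of the formal integrability established in \cite{FGPa}.

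\begin{lem}\label{four}
Let $k_1,\dots,k_4$ be non-zero integers with $\sum k_i=\sum\lambda(k_i)=0$, no two of which add up to zero. Then $B(k_1,k_2)+B(k_1,k_3)+B(k_2,k_3)=0$.
\end{lem}

\begin{lem}\label{indep}
Regard $\kappa(k,\cdot)$, $k\in\N$, as the rational functions given by \eqref{A}. Every non-trivial finite linear combination of them is non-constant.
\end{lem}

\section{Formal invariant tori}\label{sec:tori}

A \emph{set of sites} $S$ consists of finitely many positive integers, the \emph{fixed} sites, and of finitely many independent indeterminates, the \emph{free} sites. We assume that there is at least one free site. Each $k\in S$ carries an angle $\theta_k$ and an amplitude $a_k$, which is also an indeterminate. By a \emph{series} we mean a formal power series in $\e$ whose coefficients are trigonometric polynomials in $\theta$, rational in $a$ and in the free sites. The Fourier coefficients of a series $G$ are denoted by $G_\ell$, $\ell\in\Z^S$.

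We call $e_k$ the basis vectors, with $e_{-k}:=-e_k$ and $e_0:=0$, and we set
\[
|\ell|:=\sum|\ell_k|,\qquad \bk\cdot\ell:=\sum k\ell_k,\qquad \bmu\cdot\ell:=\sum\mu(k)\ell_k,\qquad \delta_\ell:=\bmu\cdot\ell-\mu(\bk\cdot\ell).
\]
A harmonic $\ell$ with non-zero \emph{momentum} $\bk\cdot\ell$ is \emph{resonant} if $\delta_\ell$ vanishes identically. Suppose that $\ell$ is resonant and $\ell_K\ne0$ for some free site $K$. Comparing the poles in $K$ of the two terms of $\delta_\ell$ gives
\begin{equation}\label{freeres}
\ell=\g\pm e_K,\qquad \g\text{ supported on the fixed sites},\qquad \bk\cdot\g=\bmu\cdot\g=0 .
\end{equation}
Hence a resonant harmonic has as momentum an integer or, up to sign, a free site.

For a finitely supported rational sequence $\g=(\g_k)_{k\in\N}$ define
\[
D_\g:=\sum_{k\in\N}\sum_{l\in S}\g_k\,\kappa(k,l)\,a_l^2 .
\]
By Lemma \ref{indep}, if $\g\neq0$ the coefficient of $a_K^2$ in $D_\g$ is non-zero for every free site $K$.

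We look for solutions of the form $U(\theta+\bk x+\omega t)$. Accordingly $\pa_x=\bk\cdot\pa_\theta$ and $\pa_t=\omega\cdot\pa_\theta$ on series, and \eqref{DP} becomes
\begin{equation}\label{torus}
(\omega\cdot\ell)\,U_\ell=\lambda(\bk\cdot\ell)\,\phi(U)_\ell,\qquad \ell\in\Z^S .
\end{equation}

\begin{prop}\label{lind}
Let $\bar v:=2\sum_{k\in S}a_k\cos\theta_k$. Equation \eqref{torus} has a unique formal solution such that $U$ is even, has no harmonics of zero momentum, and
\begin{equation}\label{lead}
U=\e\bar v+O(\e^2),\qquad U_{e_k}=\e a_k,\qquad \omega_k=\lambda(k)\Big(1+\e^2\sum_{l\in S}A(k,l)a_l^2\Big)+O(\e^3).
\end{equation}
Moreover the following holds.
\begin{itemize}
\item[(i)] The coefficients are real polynomials in $a$, in the free sites and in the reciprocals of these divisors: $1+(\bk\cdot\ell)^2$; $\delta_\ell$ with $\ell$ non-resonant of non-zero momentum; $D_\g$ with $\g=\ell-e_{\bk\cdot\ell}\ne0$ and $\ell$ resonant. If $\ell$ is non-resonant, $U_\ell$ contains the factor $\lambda(\bk\cdot\ell)$.
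\item[(ii)] The computation up to order $\e^p$ involves only harmonics with $|\ell|\le R(p)$, where $R(p)$ does not depend on $S$.
\item[(iii)] $\omega$ is even in each $a_k$. Setting $a_k=0$ for a fixed site $k$ gives the solution associated to $S\setminus\{k\}$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\omega_k=\lambda(k)+\e^2\varpi_k$ and $U=\e V+\e^2W$, with $V$ supported on the resonant harmonics and $W$ on the others. Let $v_k$ be the part of $V$ with momentum $k$. By \eqref{three}, $V^2$ has no resonant harmonics. The non-resonant part of \eqref{torus} is solved by iteration and gives
\[
W=-\tfrac12\sum_{k,l}B(k,l)v_kv_l+O(\e),
\]
where each order is polynomial in $(V,\varpi)$. The resonant part then reads
\[
-\ii\varpi\cdot\pa_\theta v_k=\tfrac12\lambda(k)\sum B(k_1,k_2)v_{k_1}v_{k_2}v_{k_3}+O(\e),
\]
with the sum over $\sum k_i=k$, $\sum\lambda(k_i)=\lambda(k)$. If a free site occurs among $k_1,k_2,k_3,-k$, then so does its opposite. By Lemma \ref{four} only the terms with $\{k_1,k_2,k_3\}=\{k,l,-l\}$ survive. Therefore
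\begin{equation}\label{bif}
-\ii\varpi\cdot\pa_\theta v_k-\lambda(k)v_k\sum_lA(k,l)v_lv_{-l}=O(\e),
\end{equation}
where $l$ runs over $\N$ and the free sites. At $\e=0$ this is solved by the leading terms in \eqref{lead}. The linearization of the left hand side at this solution splits into three kinds of blocks.

\emph{The harmonic $e_k$, $k\in S$.} The unknown is $\varpi_k$, and it is multiplied by $a_k$. The whole construction is invariant under $(a_k,\theta_k)\mapsto(-a_k,\theta_k+\pi)$. Hence this component of \eqref{bif} is odd in $a_k$, and we divide it by $a_k$.

\emph{A resonant harmonic $\ell$ with momentum $k\notin\pm S$.} The coefficient $V_\ell$ is multiplied by $\varpi\cdot\ell-\lambda(k)\sum_{l\in S}A(k,l)a_l^2$. This equals $D_{\ell-e_k}$, because $\ell-e_k$ has zero momentum.

\emph{The harmonics $\g\pm e_k$, $k\in S$, for a given $\g\ne0$ with $\bk\cdot\g=\bmu\cdot\g=0$.} Their coefficients $x_k^\pm$ are mapped to
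\[
D_\g x_k^\pm\mp\lambda(k)a_k\sum_{l\in S}A(k,l)a_l(x_l^++x_l^-).
\]
This is $D_\g$ times the identity plus a matrix of square zero.

All the blocks are invertible, and their inverses preserve evenness and increase $|\ell|$ by at most $2$. So \eqref{bif} has a unique solution, computed order by order, and (i), (ii) follow. The blocks remain invertible when $a_k=0$ for a fixed site $k$. Item (iii) then follows from uniqueness and from the symmetry above.
\end{proof}

\section{Reduction of the characteristic flow}\label{sec:char}

\subsection{Choice of the resonance}

\begin{lem}\label{dense}
Given $u_*,s,\varrho$, there are $N\ge4$, amplitudes $a^0\in(0,\infty)^N$, angles $\theta^0\in\T^N$ and a primitive integer vector $\ell_*$, supported on $\{1,2,3\}$, such that
\[
\Big\|u_*-2\sum_{k=1}^Na_k^0\cos(kx+\theta^0_k)\Big\|_s<\frac\varrho4,\qquad \bmu\cdot\ell_*=0,\qquad k_*:=\bk\cdot\ell_*\ne0 .
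\]
Moreover $|\ell_*|$ is even, and $D_{\ell_*}$, restricted to the variables $a_1,\dots,a_N$, is a non-zero form which vanishes at $a^0$.
\end{lem}

\begin{proof}
We have $(\mu(1),\mu(2),\mu(3))=\frac3{10}(5,4,3)$. The integer vectors orthogonal to it have the basis $\ell'=(2,-1,-2)$, $\ell''=(1,-2,1)$, with momenta $-6$ and $0$. By Lemma \ref{indep}, for $N$ large the forms $D_{\ell'}$ and $D_{\ell''}$ in $a_1,\dots,a_N$ are linearly independent. Their ratio is then non-constant on every open set. In particular, on the open set of amplitudes which approximate $u_*$, it takes a value $-q/2^m$ with $q$ odd and $m\ge1$. We choose $\ell_*=2^m\ell'+q\ell''$.
\end{proof}

From now on
\[
S=\{1,\dots,N\}\cup\{L,K_0,K_1,\dots,K_r\},
\]
where $L,K_0,\dots,K_r$ are free. The number $r\ge1$ depends only on $\ell_*$ and $n$, and is fixed in section \ref{sec:open}.

Choose $j\le N$ such that $a_j^2$ occurs in $D_{\ell_*}$, and denote by $a'$ the other amplitudes. On the complex hypersurface $\Sigma:=\{D_{\ell_*}=0\}$, the quantity $a_j^2$ is a diagonal quadratic form in $a'$ of rank at least $3$. Hence the rational functions on $\Sigma$ form a field $\mathbb F$, a quadratic extension of $\mathbb C(a',L,K_0,\dots,K_r)$.

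Let $\g\notin\Q\ell_*$. On $\Sigma$ we have $D_\g=D_{\g-q\ell_*}$, where $q\in\Q$ is chosen so that $a_j$ disappears. By Lemma \ref{indep},
\begin{equation}\label{nondeg}
\parbox{0.82\textwidth}{$D_\g\ne0$ at every point of $\Sigma$ where the free sites are transcendental numbers and the entries of $a'$ are algebraically independent over the field they generate.}
\end{equation}
In particular $D_\g\ne0$ in $\mathbb F$.

\subsection{Straightening the integrable part}
On the formal torus, $\cD=\omega\cdot\pa_\theta+c(U)\,\bk\cdot\pa_\theta$. For $f=0$ the density $F^{1/3}$ is invariant under this vector field. We use it to remove everything which does not come from $f$.

\begin{lem}\label{straight}
There is a series $\beta=O(\e)$ such that, in the angles $\Theta=\theta+\bk\beta(\theta)$,
\begin{gather}
\cD=\Omega\cdot\pa_\Theta+b(\Theta)\,\bk\cdot\pa_\Theta,\qquad b=\mathtt b\,\e^d\,\bar v(\Theta)^d+O(\e^{d+1}),\qquad \mathtt b:=-\frac{f^{(n)}(0)}{d!}\ne0,\notag\\
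\Omega_k=\mu(k)+\e^2\sum_{l\in S}\kappa(k,l)a_l^2+O(\e^3).\label{Omega}
\end{gather}
The only new divisors are the non-zero momenta $\bk\cdot\ell$ and the forms $D_\g$ with $\g\ne0$, $\bk\cdot\g=0$.
\end{lem}

\begin{proof}
Let $\langle\cdot\rangle$ be the projection on the harmonics of zero momentum, and write $c=c(U)$. By \eqref{momentum},
\[
(F^{1/3})_t+(cF^{1/3})_x=-f''(U)_x+O(\e^{d+1}).
\]
Thus $\pa_t\langle F^{1/3}\rangle=O(\e^{d+1})$, and $\rho:=F^{1/3}/\langle F^{1/3}\rangle$ satisfies the same equation. Put $\beta:=\pa_x^{-1}(\rho-1)+\beta_0$, with $\beta_0=\langle\beta_0\rangle$ to be chosen. Then $c+\cD\beta=\beta_t+c\rho$, whose $x$-derivative is $\rho_t+(c\rho)_x$. It follows that
\[
c+\cD\beta=\pa_t\beta_0+\langle c\rho+f''(U)\rangle-f''(U)+O(\e^{d+1}).
\]
Since $\langle\rho\rangle=1$, $\langle U\rangle=0$ and $\rho=1-\frac\e3(1-\pa_{xx})\bar v+O(\e^2)$,
\[
\langle c\rho+f''(U)\rangle=-1-\tfrac23\e^2\sum_{l\in S}(1+l^2)a_l^2+O(\e^3).
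\]
Call $-\mathtt m$ the average of this series in $\theta$, and choose $\beta_0$ so as to cancel its other harmonics. The divisors are $\omega\cdot\g=\bmu\cdot\g+\e^2D_\g+O(\e^3)$, with $\bmu\cdot\g$ rational, so $\beta_0=O(\e)$. The lemma follows with $\Omega:=\omega-\mathtt m\bk$ and $b:=c+\cD\beta+\mathtt m$.
\end{proof}

\subsection{The resonant drift}
Let $\Pi$ be the projection on the harmonics in $\Z\ell_*$, with respect to the angles $\Theta$. If $\g\notin\Z\ell_*$ and $\bmu\cdot\g$ vanishes identically, then $\Omega\cdot\g=\e^2(D_\g+O(\e))$ and \eqref{nondeg} applies. Since $b=O(\e^3)$, we can solve by iteration
\[
\Omega\cdot\pa_\Theta g+(\mathrm I-\Pi)\big[b(1+\bk\cdot\pa_\Theta g)\big]=0,\qquad \Pi g=0,
\]
and $g=O(\e)$. Define
\[
Z:=\Pi\big[b(1+\bk\cdot\pa_\Theta g)\big]=O(\e^d),\qquad \psi:=\ell_*\cdot\Theta+k_*g=\ell_*\cdot\theta+O(\e).
\]
Then $b+\cD g=Z$. Denoting by $Z_0$ the average of $Z$, we obtain
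\begin{equation}\label{phase}
\cD\psi=\e^2\Delta+k_*(Z-Z_0),\qquad \Delta:=\e^{-2}(\Omega\cdot\ell_*+k_*Z_0)=D_{\ell_*}+O(\e).
\end{equation}
For $\ell\in\Z\ell_*$ the iteration gives
\begin{equation}\label{paths}
Z_\ell=\sum_{q\ge0}(-1)^q\sum_{\g_1,\dots,\g_q\notin\Z\ell_*}b_{\g_1}\prod_{i=1}^q\frac{\bk\cdot\g_i}{\Omega\cdot\g_i}\,b_{\g_{i+1}-\g_i},\qquad \g_{q+1}:=\ell .
\end{equation}
At each order in $\e$ only finitely many paths $0,\g_1,\dots,\g_q,\ell$ contribute.

On $\Sigma$ there is a unique $\alpha\in\e\,\mathbb F[[\e]]$ such that the substitution $a_j\mapsto a_j+\alpha$ makes $\Delta$ vanish. We call this substitution the \emph{tuning}.

\section{Opening of the tongues}\label{sec:open}

We first fix $r$. Walk from $0$ to $\ell_*$ in $\Z^N$ by unit steps, in the following order: add the positive entries of $\ell_*$, add $e_4$, add the negative entries of $\ell_*$, subtract $e_4$. The number of steps is even. Since $\mu(4)=\frac{12}{17}\notin\frac3{10}\Z$, the values of $\bmu\cdot\ell$ at the intermediate points are positive and pairwise distinct.

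If $n$ is odd, let $\ell_1,\dots,\ell_r$ be all the intermediate points. If $n$ is even, keep only those reached after an even number of steps. Set
\[
\mu_i:=\bmu\cdot\ell_i,\qquad \g_i^*:=\ell_i+e_L+e_{K_i},\qquad t_i:=\bmu\cdot\g_i^*=\mu_i+\mu(L)+\mu(K_i).
\]
The steps of the path
\begin{equation}\label{star}
0,\ \g_1^*,\ \dots,\ \g_r^*,\ \ell_*
\end{equation}
have length $3$ if $d$ is odd and $4$ if $d$ is even. Each coefficient $(\bar v^d)_\g$ is a polynomial in $a$ with non-negative coefficients. It is non-zero when $d-|\g|$ is even and non-negative, and so it is non-zero on each step of \eqref{star}.

\begin{prop}\label{open}
After the tuning, the coefficient of $\e^{d(r+1)}$ in $Z_{\ell_*}$ is a non-zero element of $\mathbb F$.
\end{prop}

\begin{proof}
\textbf{Step 1: a singular point.} Choose algebraically independent complex values for $L$, $K_0$ and $a'$. Determine $K_1,\dots,K_r$ from $t_1=\dots=t_r=0$, and $a_j\neq0$ from $D_{\ell_*}=0$. This is a point $\mathfrak p\in\Sigma$ to which \eqref{nondeg} applies. The functions $(t,L,K_0,a')$ are local coordinates on $\Sigma$ near $\mathfrak p$.

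Let $\Bbbk:=\overline\Q(\mu(L),\mu(K_0))$. Each free site $K$ is a root of the polynomial $\mu(K)X^2-3X+\mu(K)\in\Bbbk[X]$, whose other root is $1/K$. The discriminants are
\[
9-4\mu(K_0)^2,\qquad 9-4\mu(L)^2,\qquad 9-4(\mu(L)+\mu_i)^2\quad(1\le i\le r).
\]
No non-empty product of distinct ones is a square in $\Bbbk$. Indeed $0,\mu_1,\dots,\mu_r$ are distinct, so in each variable on which the product depends its largest root is simple. Therefore the Galois group of the free sites over $\Bbbk$ is generated by the independent inversions $K\mapsto1/K$.

By Lemma \ref{indep}, $a_j^2$ is a non-constant rational function of $K_0$, and $K_0$ is transcendental over $\overline\Q(L,K_1,\dots,K_r,a')$. Hence
\begin{equation}\label{algind}
\text{the entries of $a$ are algebraically independent over }\overline\Q(L,K_1,\dots,K_r).
\end{equation}

\smallskip\noindent\textbf{Step 2: the divisors at $\mathfrak p$.} Suppose that $\ell$ has a non-zero free component, and let $x:=\bk\cdot\ell$. An inversion moves $x$, so $x\notin\Bbbk$. In particular $x\ne0,\pm\ii$.

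If $\delta_\ell$ vanishes at $\mathfrak p$, then $\mu(x)\in\Bbbk$, so the conjugates of $x$ are $x$ and $1/x$. Two non-zero free components would give at least three conjugates. Thus $x=mK+q$ for a single free site $K$ and integers $m\ne0$, $q$. The product of the conjugates is
\[
1=m^2+q^2+3mq/\mu(K).
\]
As $\mu(K)$ is transcendental, $q=0$ and $m=\pm1$. Then $\ell$ has the form \eqref{freeres}, and $\delta_\ell$ is not one of our divisors.

Together with \eqref{nondeg}, this shows that the coefficients of $b$ and $\Omega$ are holomorphic near $\mathfrak p$.

Next consider a divisor $\Omega\cdot\g$ in \eqref{paths}. Write $\g=\sum_{i=1}^r\nu_i\g_i^*+\g'$ with $\nu_i:=\g_{K_i}$, so that $\bmu\cdot\g=\nu\cdot t+\bmu\cdot\g'$. The number $\bmu\cdot\g'$ vanishes at $\mathfrak p$ only if it vanishes identically. There are three cases:
\begin{itemize}
\item[(a)] $\bmu\cdot\g\ne0$ at $\mathfrak p$;
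\item[(b)] $\Omega\cdot\g=\e^2(D_\g+O(\e))$, with $D_\g\ne0$ at $\mathfrak p$;
\item[(c)] $\Omega\cdot\g=\nu\cdot t+O(\e^2)$ with $\nu\ne0$, and $\g'$ is supported on the fixed sites.
\end{itemize}

\smallskip\noindent\textbf{Step 3: the most singular terms.} For $w\ge0$ let $\cF_w$ be the set of series $\sum_{p\ge w}\e^pG_p$ of the following kind. Each $G_p$ is a finite sum of fractions whose numerator is holomorphic in $(t,L,K_0,a)$ near $\mathfrak p$, and whose denominator is a product of powers of at most $(p-w)/d$ distinct linear forms $\nu\cdot t$. These classes decrease with $w$, are stable under $\pa_{a_j}$, and satisfy $\cF_w\cF_{w'}\subset\cF_{w+w'}$.

In \eqref{paths} we have $b_{\g_1}\in\mathtt b\e^d(\bar v^d)_{\g_1}+\cF_{d+1}$. The $i$-th factor of the product lies in $\cF_d$ in case (a), and in $\cF_{d-2}\subset\cF_1$ in case (b). In case (c) it equals
\[
\mathtt b\,\e^d\,\frac{\bk\cdot\g_i}{\bmu\cdot\g_i}\,(\bar v^d)_{\g_{i+1}-\g_i}\in\cF_0
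\]
up to an element of $\cF_1$. It follows that $Z_0,Z_{\ell_*}\in\cF_d$ and $\Delta-D_{\ell_*}\in\cF_1$. Solving for the tuning by iteration gives $\alpha\in\cF_1$. Hence the tuning changes $Z_{\ell_*}$ by an element of $\cF_{d+1}$.

The coefficient in the statement is therefore
\begin{equation}\label{principal}
(-1)^r\mathtt b^{r+1}\sum_{\g_1,\dots,\g_r\text{ of type (c)}}\ \prod_{i=0}^r(\bar v^d)_{\g_{i+1}-\g_i}\prod_{i=1}^r\frac{\bk\cdot\g_i}{\bmu\cdot\g_i},\qquad \g_0=0,\quad\g_{r+1}=\ell_*,
\end{equation}
plus fractions which involve fewer than $r$ distinct linear forms.

\smallskip\noindent\textbf{Step 4: the residue.} Restrict to $\Sigma$ and freeze $(L,K_0,a')$ at their values at $\mathfrak p$. Expand in Laurent series in the region $|t_1|\ll\dots\ll|t_r|\ll1$, and take the coefficient of $(t_1\cdots t_r)^{-1}$.

The \emph{leading term} of $\nu\cdot t$ is the non-zero term $\nu_it_i$ with the largest $i$. A variable which leads in none of the forms of a fraction occurs in its expansion with non-negative powers only. So the fractions with fewer than $r$ forms give no contribution. A path in \eqref{principal} contributes only if its $r$ forms have distinct leading variables; we call such paths \emph{triangular}.

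For a triangular path the denominator is homogeneous of degree $r$. Its contribution is the numerator at $\mathfrak p$, divided by the product of the leading coefficients $\nu_{\rm lead}(\g_i)$. Up to the factor $(-1)^r\mathtt b^{r+1}$, the residue is
\begin{equation}\label{residue}
\sum_{\text{triangular}}\ \prod_{i=0}^r(\bar v^d)_{\g_{i+1}-\g_i}\prod_{i=1}^r\frac{\bk\cdot\g_i}{\nu_{\rm lead}(\g_i)} .
\end{equation}
In case (c) one has $\bk\cdot\g\in\sum\nu_iK_i+\Z L+\Z$. Thus \eqref{residue} is a polynomial of degree at most $r$ in $K_1,\dots,K_r$, with coefficients in $\Q[L,a]$. By triangularity the coefficient of $K_1\cdots K_r$ is
\[
\sum_{\text{triangular}}\ \prod_{i=0}^r(\bar v^d)_{\g_{i+1}-\g_i}.
\]
This polynomial in $a$ has non-negative coefficients, and it is not zero because \eqref{star} is triangular. By \eqref{algind} it does not vanish at $\mathfrak p$.

By Step 1 and \eqref{algind}, the square-free monomials in $K_1,\dots,K_r$ form a basis of the field they generate over $\overline\Q(L,a)$. Every other monomial of \eqref{residue} omits some $K_i$, and so has no component along $K_1\cdots K_r$. Hence the residue is not zero.
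\end{proof}

\section{The approximate solution}\label{sec:app}

Set $E:=d(r+1)+1$. From now on $O(\cdot)$ refers to estimates as $\e\to0$ which are uniform in $t\in\R$ and hold for any number of $x$-derivatives.

\begin{prop}\label{approx}
For every integer $M\ge E$ there are positive integers $h<E$ and $R_*$ such that, for all small $\e$, the following objects exist.
\begin{itemize}
\item[(i)] A real trigonometric polynomial $\bar u(t,\cdot)=O(\e)$, with zero mean and degree at most $R_*$, such that
\[
\|\bar u(0)-\e u_*\|_s\le\varrho\e/2,\qquad \bar u_t=J\phi(\bar u)+O(\e^M).
\]
\item[(ii)] A phase $\psi\colon\R\times\T\to\T$ with $\psi_x=k_*+O(\e)$ and
\[
\psi_t+c(\bar u)\psi_x=\e^hX(\psi)+O(\e^{h+1}).
\]
Here $X$ is a real trigonometric polynomial independent of $\e$, and at some point $\psi_0$ one has $X(\psi_0)=0$ and $X'(\psi_0)=\min X'<0$.
\item[(iii)] For each $k\in\Z\setminus\{0\}$, a function $z_k=e^{\ii\vartheta_k(t)}(e^{\ii kx}+O_k(\e))$ with $\vartheta_k$ real, with zero mean and with Fourier support in $[k-R_*,k+R_*]$, such that
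\[
\pa_tz_k=J(\phi'(\bar u)z_k)+\sum_l\cN_{kl}z_l+O_k(\e^M).
\]
The matrix $\cN$ is bounded, independent of $t$, supported on $|k|,|l|\le R_*$, and $\cN^2=0$.
\end{itemize}
\end{prop}

When the free sites are given integer values we must avoid creating new resonances. This is ensured by the next lemma, proved in Appendix \ref{appA}.

\begin{lem}\label{arith}
Let $S'\subset\N$ be finite and $R\in\N$. There are infinitely many integers $K>\max S'$ with the following property. Let $\g$ be an integer sequence supported on $S'\cup\{K\}$ and on at most two other positive integers. If $|\g|\le R$ and $\bk\cdot\g=\bmu\cdot\g=0$, then $\g_K=0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{approx}]
All series are truncated at order $\e^{M+1}$. Let $R:=R(M+1)$ be as in Proposition \ref{lind}. We shall use that proposition for $S$, and also for $S\cup\{k\}$ with $k>N$ an additional fixed site.

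\smallskip\noindent\emph{Choice of the parameters.} As $k$ varies, only finitely many sequences $\g$ occur in the divisors $D_\g$ for $S\cup\{k\}$. To see this, let $\g=\ell-e_{\bk\cdot\ell}$ with $\ell$ resonant and $|\ell|\le R$, and write the fixed part of $\ell$ as $\ell'+me_k$ with $\ell'\in\Z^N$. If $\ell$ has a free component, \eqref{freeres} gives $m=0$ or $k\le RN$. Otherwise
\[
\bmu\cdot\ell'+m\mu(k)=\mu(\bk\cdot\ell'+mk).
\]
This equation has finitely many solutions $k$ unless it is an identity in $k$. In that case $m=0$, or $m=\pm1$ and $\bk\cdot\ell'=0$, and $\g$ does not depend on $k$.

These $\g$ are non-zero and have zero momentum, so \eqref{nondeg} applies to them. Consider the following finite list of non-zero elements of $\mathbb F$: the corresponding $D_\g$ at $a_k=0$; the amplitude $a_j$; the divisors used in sections \ref{sec:tori} and \ref{sec:char} for the truncated series associated to $S$; the coefficient in Proposition \ref{open}. Taking norms, we find a non-zero polynomial in $a'$ and in the free sites, outside whose zeros all of them are defined and non-zero.

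We now assign integer values to the free sites, one after the other. At each step we use Lemma \ref{arith}, with $R+1$ in place of $R$ and with $S'$ the set of the sites already chosen. Since infinitely many values are available, we can keep the polynomial non-zero.

Then we choose positive amplitudes $a'$ outside its zeros, close to $a^0$ on the fixed sites and very small on the others. The equation $D_{\ell_*}=0$ has a solution $a_j$ close to $a_j^0$. We may require that $\bar v(\theta^0+\bk x)$ be within $\varrho/3$ of $u_*$ in $H^s$, where $\theta^0$ is extended by zero.

\smallskip\noindent\emph{Proof of (i) and (ii).} At these parameters, after the tuning,
\[
k_*(Z-Z_0)=\e^hX_1(\ell_*\cdot\Theta)+O(\e^{h+1}),
\]
where $d\le h<E$ and $X_1$ is a non-constant real trigonometric polynomial. Let $\psi_0$ be a minimum point of $X_1'$. Since $\pa_{a_j}D_{\ell_*}\ne0$, by adding to the tuned $a_j$ a constant multiple of $\e^{h-2}$ we obtain
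\[
\e^2\Delta=-\e^hX_1(\psi_0)+O(\e^{h+1}).
\]
This changes $Z$ by $O(\e^{d+h-2})=O(\e^{h+1})$. We evaluate the truncations of $U$ and $\psi$ at these amplitudes and at $\theta=\theta^0+\bk x+\omega t$. Then (i) follows from Proposition \ref{lind}, and (ii) from \eqref{phase} with $X:=X_1-X_1(\psi_0)$.

\smallskip\noindent\emph{Proof of (iii).} We set $z_{-k}:=\overline{z_k}$. For $k\in S$ take
\[
z_k:=(2\e)^{-1}\big(\pa_{a_k}U-\ii a_k^{-1}\pa_{\theta_k}U\big).
\]
The linearized operator $\pa_t-J\phi'(U)$ annihilates $\pa_{\theta_k}U$ and maps $\pa_{a_k}U$ to $-\pa_{a_k}\omega\cdot\pa_\theta U$. This gives the matrix $\cN$.

For $k\in\N\setminus S$ consider the formal torus $U^+$ with sites $S\cup\{k\}$. By Proposition \ref{lind}(iii), $\e^{-1}\pa_{a_k}U^+|_{a_k=0}$ solves the equation linearized at $U$, whose coefficients do not depend on $\theta_k$. We let $z_k$ be its component along $e^{\ii\theta_k}$, evaluated at $\theta_k=kx+\omega_kt$.

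It remains to check that the divisors of $U^+$ do not vanish at our parameters. The $D_\g$ are in the list above. Suppose that $\delta_\ell$ vanishes, where $|\ell|\le R$, and let $k'\in\Z$ be the value of $\bk\cdot\ell$. Apply Lemma \ref{arith} to $\ell-e_{k'}$, starting from the largest site. We find that this sequence vanishes at all the free sites. So either $\ell$ has no free component or it has the form \eqref{freeres}. In both cases $\delta_\ell$ vanishes identically, and it is not a divisor.

Finally $\bar u$ and $z_k$ have zero mean, because of the factor $\lambda(\bk\cdot\ell)$ in Proposition \ref{lind}(i). We can take $R_*=R\max S$.
\end{proof}

\section{Wave breaking}\label{sec:break}

The \emph{wave action} of a function with zero mean is
\[
\cA(w):=\sum_{k\ne0}\frac{|w_k|^2}{|\lambda(k)|}.
\]
The following interpolation inequalities need only a one-sided bound on the slope, in the spirit of Ole\u\i nik's estimate (compare \cite{MX}). They are proved in Appendix \ref{appB}.

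\begin{lem}\label{interp}
If $w\in C_0^\infty$ and $w_x\le G$, then
\[
\|w\|_{L^\infty}\lesssim\cA(w)^{1/4}G^{1/2},\qquad \|w\|_{L^3}^3\lesssim G\,\cA(w).
\]
\end{lem}

We apply Proposition \ref{approx} with $M:=E(4s+28)$ and define
\[
\s:=\e^h|X'(\psi_0)|,\qquad Q:=\lceil\e^{-2E}\rceil,\qquad \eta:=\e^{2E(s+4)},\qquad T:=\frac1{2\s}\log\frac{20\s}\eta .
\]
For small $\e$ we have $\e^E\lesssim\e\s$ and $T\le\e^{-E}$, and $\e\s T\to0$. We also put $\cA_0:=\eta^2Q^{-3}$, which is comparable to $\e^{E(4s+22)}$.

Since $k_*\ne0$ there is $x_0$ with $\psi(0,x_0)=\psi_0$. Let
\[
u_\e:=\bar u(0)-\eta Q^{-1}\sin\big(Q(x-x_0)\big).
\]
The added term has $H^s$ norm $O(\e^{10E})$, so $\|u_\e-\e u_*\|_s\le\varrho\e$.

Let $u$ be the solution with a datum $u_0\in C_0^\infty$ such that $\|u_0-u_\e\|_2\le\e^M$. Call $T_*$ its maximal existence time and set $w:=u-\bar u$. We claim that, for $t<T_*$ and $t\le T$,
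\begin{equation}\label{boot}
w_x\le4\eta e^{2\s t},\qquad \cA(w)\le\e^{-1}\cA_0 .
\end{equation}
Both inequalities are strict at $t=0$, where $\cA(w)\lesssim\cA_0$. We assume them on an initial time interval and improve them. Since $\eta e^{2\s t}\le20\s$, Lemma \ref{interp} gives
\begin{equation}\label{small}
\|w\|_{L^\infty}+\e^M\lesssim\e\s\,\eta e^{\s t}\le\e\s,\qquad \|w\|_{L^2}^2\lesssim(\e^{-1}\cA_0)^{2/3}.
\end{equation}

\subsection{Estimate of the wave action}
The difference satisfies
\begin{equation}\label{weq}
w_t=J\big(\phi'(\bar u)w+\mathcal R\big)+O(\e^M),\qquad |\mathcal R|\lesssim w^2 .
\end{equation}
Up to $O(\e^M)$, the function $\phi'(\bar u)$ is a real trigonometric polynomial $\mathtt h$ whose degree is bounded by some $N_*\ge R_*$ independent of $\e$. Its contribution to $\frac d{dt}\cA(w)$ is
\[
2\,\mathrm{Re}\sum_{k,l}\ii\,\mathrm{sgn}(k)\,\mathtt h_{k-l}w_l\overline{w_k}=\ii\sum_{k,l}\big(\mathrm{sgn}(k)-\mathrm{sgn}(l)\big)\mathtt h_{k-l}w_l\overline{w_k}.
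\]
Only indices of opposite signs appear, so $|k|,|l|\le N_*$. The Hilbert transform is bounded on $L^3$, so $\mathcal R$ contributes at most $C\|w\|_{L^3}^3$. By Lemma \ref{interp},
\begin{equation}\label{dA}
\frac d{dt}\cA(w)\lesssim\eta e^{2\s t}\cA(w)+\max_{|k|\le N_*}|w_k|^2+\e^M .
\end{equation}

The low modes are controlled by the symplectic pairings
\[
\zeta_k:=\int_\T(J^{-1}w)\,\overline{z_k}\,dx,\qquad 0<|k|\le N_*+MR_* .
\]
When we differentiate $\zeta_k$ in time, the terms containing $\phi'(\bar u)$ cancel, because $J$ is skew-adjoint and $w,z_k$ have zero mean. By \eqref{weq} and Proposition \ref{approx}(iii),
\[
\dot\zeta=\overline\cN\zeta+O(\|w\|_{L^2}^2+\e^M).
\]
Moreover $\zeta(0)=O(\e^M)$, since $\pm Q$ is outside the Fourier support of these $z_k$. As $\cN^2=0$, \eqref{small} gives
\[
|\zeta|\lesssim T^2\big((\e^{-1}\cA_0)^{2/3}+\e^M\big).
\]
The form of $z_k$ implies $|w_k|\lesssim|\zeta_k|+\e\max_{|l-k|\le R_*}|w_l|$. Iterating $M$ times we get
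\[
\max_{|k|\le N_*}|w_k|\lesssim|\zeta|+\e^M .
\]
Finally $\int_0^T\eta e^{2\s t}dt\le10$. Gronwall's inequality applied to \eqref{dA} yields
\[
\cA(w)\lesssim\cA_0+T^5\big((\e^{-1}\cA_0)^{4/3}+\e^M\big)\lesssim\cA_0,
\]
where we used $T\le\e^{-E}$ and $\cA_0^{1/3}\lesssim\e^{22E/3}$. This improves the second bound in \eqref{boot}.

\subsection{Growth of the slope}
Let $\cD$ be the derivative along the characteristics of $u$. Subtracting from \eqref{riccati} the corresponding equation for $\bar u$ we find
\[
\cD w_x=-2c(\bar u)_xw_x-c'(u)w_x^2+\mathcal E,\qquad |\mathcal E|\lesssim(\|w\|_{L^\infty}+\e^M)(1+|w_x|).
\]
Put $\rho:=\psi_x/k_*=1+O(\e)$. By Proposition \ref{approx}(ii) and \eqref{small}, up to errors bounded by $C\e\s$,
\[
\cD\psi=\e^hX(\psi),\qquad \cD\rho=\big(\e^hX'(\psi)-c(\bar u)_x\big)\rho .
\]
Hence $y:=w_x/\rho^2$ satisfies
\begin{equation}\label{yeq}
\big|\cD y+2\e^hX'(\psi)\,y+c'(u)\rho^2y^2\big|\le C\e\s\big(|y|+\eta e^{\s t}\big),
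\end{equation}
and $c'(u)\rho^2\ge\frac12$.

We have $-\e^hX'\le\s$ everywhere. So, wherever $y\ge0$,
\[
\cD y\le(2+C\e)\s y+C\e\s\eta e^{\s t}.
\]
Initially $y\le(1+C\e)\eta$, and $\e\s T\to0$. Therefore $y\le2\eta e^{2\s t}$ and $w_x\le3\eta e^{2\s t}$. This improves the first bound in \eqref{boot} and proves the claim.

Now follow the characteristic issuing from $x_0$. The point $\psi_0$ is a non-degenerate attracting zero of $X$, so $|\psi-\psi_0|\lesssim\e$ along it. By \eqref{yeq} the function $Y:=-y$ satisfies
\[
\dot Y\ge(2-C\e)\s Y+\tfrac12Y^2-C\e\s\eta e^{\s t}
\]
while it is positive, and $Y(0)\ge(1-C\e)\eta$. As long as $Y\ge\frac12\eta e^{\s t}$ the last term can be absorbed, and
\[
\dot Y\ge\s_1Y+\tfrac12Y^2,\qquad \s_1:=(2-C'\e)\s .
\]
This inequality preserves the condition $Y\ge\frac12\eta e^{\s t}$. It also forces $Y$ to become infinite no later than the time at which $e^{\s_1t}=1+2\s_1/Y(0)$. For small $\e$,
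\[
1+2\s_1/Y(0)\le1+8\s/\eta<10\s/\eta\le e^{\s_1T}.
\]
We conclude that $T_*\le T$.

\subsection{Conclusion of the proof of Theorems \ref{main} and \ref{rigid}}
By \eqref{boot} and \eqref{small}, on $[0,T_*)$ we have $|u|\lesssim\e$, and $u_x$ is bounded from above. By the continuation criterion $\min_xu_x$ is unbounded from below. By \eqref{riccati} it decreases once it is below a fixed constant, so it tends to $-\infty$. This proves Theorem \ref{main}, with $\mathtt C\ge M$ large enough.

If $f\equiv0$, small data in $H^3$ have $F>0$, and \eqref{momentum} preserves this inequality. Since $1-u=\Lambda F$ and $\int_\T F\,dx=2\pi$, the $C^1$ norm of $u$ stays bounded. This is the known statement (i) of Theorem \ref{rigid}.

If $f\not\equiv0$ is analytic, \eqref{hyp} holds. Let $\mathfrak B$ be the interior in $C_0^\infty$ of the set of breaking data. By Theorem \ref{main} each open set $\bigcup_{i\ge m}\e_i^{-1}\mathfrak B$ is dense. Their intersection over $m$ is the residual set in (ii). \qed

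\appendix

\section{Non-degeneracy conditions}\label{appA}

\begin{proof}[Proof of Lemma \ref{indep}]
The denominator in \eqref{A} vanishes at the roots of $l^2\pm kl+k^2+3$, which have modulus $\sqrt{k^2+3}$. At these points $1+l^2\ne0$ and $2+k^2+l^2=-1\mp kl\ne0$, so they are poles of $\kappa(k,\cdot)$. Different values of $k$ give disjoint sets of poles. Hence every non-trivial combination has a pole.
\end{proof}

\begin{proof}[Proof of Lemma \ref{arith}]
We use the theorem of Chebyshev and Markov (see \cite{Hoo}): the greatest prime factor of $\prod_{K\le x}(1+K^2)$, divided by $x$, tends to infinity with $x$. It provides infinitely many $K$ such that $1+K^2$ has a prime factor $\mathtt p>8R^2K$.

Take such a $K$ large and suppose $\g_K\ne0$. The sum $\sum_{l\in S'}\g_l\mu(l)$ belongs to a finite set independent of $K$. Whether it vanishes or not,
\[
\Big|\sum_{l\in S'\cup\{K\}}\g_l\mu(l)\Big|\ge\frac1K .
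\]
Since $\bmu\cdot\g=0$, one of the remaining points of the support of $\g$ is at most $6RK$. Since $\bk\cdot\g=0$, the other one, if present, is at most $7R^2K$.

Thus no point $l\ne K$ of the support is congruent to $\pm K$ modulo $\mathtt p$, and $\mathtt p$ does not divide $1+l^2$. The term $\g_K\mu(K)$ is then the only one in $\bmu\cdot\g$ with $\mathtt p$ in its denominator. This contradicts $\bmu\cdot\g=0$.
\end{proof}

\section{Technical lemmata}\label{appB}

\begin{proof}[Proof of Lemma \ref{four}]
Let $x=k_1+k_2$, $y=k_1+k_3$, $z=k_2+k_3$, and put $p=k_1k_2$, $p'=k_3k_4$, $\pi_4=pp'$. Then
\[
4p=x^2-(y-z)^2,\qquad 4p'=x^2-(y+z)^2,
\]
so $p-p'=yz\ne0$. The resonance gives $B(k_1,k_2)=B(k_3,k_4)=:B$. By \eqref{B}, $p$ and $p'$ are the two roots of
\[
(4+x^2)\big((1-X)^2+x^2\big)=3BX(3+x^2-X).
\]
Their product and their sum give
\[
3\pi_4B=(4+x^2)(1+x^2-\pi_4),\qquad p+p'=3+x^2-\pi_4 .
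\]
Set $s_2=x^2+y^2+z^2$ and $s_4=x^4+y^4+z^4$. The second identity says that $\pi_4=3+s_2/2$. The formulas for $p,p'$ give $16\pi_4=2s_4-s_2^2$. Summing the first identity over $x,y,z$, we find that $3\pi_4$ times the sum in the statement equals
\[
12+5s_2+s_4-\pi_4(12+s_2)=12+5s_2+\tfrac12s_2^2-\pi_4(4+s_2)=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{interp}]
We may assume $w\neq0$, so that $G>0$. Let $\chi\ge0$ be smooth, supported in $(0,1)$, with integral one. For $\tau>0$ set
\[
w_\tau^\pm(x):=\int w(x\pm\tau y)\chi(y)\,dy .
\]
The hypothesis gives $w^+_\tau-\tau G\le w\le w^-_\tau+\tau G$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
\[
\|w^\pm_\tau\|_{L^\infty}\lesssim\tau^{-1}\cA(w)^{1/2},\qquad \int_0^\infty\|w_\tau^\pm\|_{L^2}^2\,d\tau\lesssim\cA(w).
\]
Optimizing in $\tau$ gives the first inequality.

If $|w(x)|>2\tau G$, then $|w^\pm_\tau(x)|>\tau G$ for one of the two signs. By Chebyshev's inequality,
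\[
\|w\|_{L^3}^3=24G^3\int_0^\infty\tau^2\big|\{|w|>2\tau G\}\big|\,d\tau\le24G\sum_\pm\int_0^\infty\|w^\pm_\tau\|_{L^2}^2\,d\tau\lesssim G\cA(w).\qedhere
\]
\end{proof}

\end{document}
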